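\documentclass[12pt]{amsart}
\usepackage{amssymb}

\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{vlem}[subsection]{Vanishing Lemma}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prp}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[subsection]{Definition}

\newcommand{\bH}{\mathbf H}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bP}{\mathbf P}
\newcommand{\bF}{\mathbf F}
\newcommand{\bM}{\mathbf M}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\PSL}{\operatorname{PSL}_2(\mathbf R)}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title{Fibered surfaces which move but do not degenerate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We work over the complex numbers. A \emph{curve} is smooth, projective
and connected unless we say otherwise.

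\subsection{The problem}
A \emph{Kodaira fibration} is a non-isotrivial family $S\to B$ of curves
of genus $\gamma\ge2$ over a curve $B$, that is, a nonconstant morphism
$B\to\cM_\gamma$. It defines a point in each of three coarse moduli
spaces:
\begin{itemize}
\item Gieseker's space $\bM$ of surfaces of general type \cite{Gie};
\item its completion $\overline{\bM}$ by stable surfaces, due to
Koll\'ar, Shepherd-Barron and Alexeev \cite{KSB,Ale};
\item the space $\bF$ of stable fibered surfaces of Abramovich and
Vistoli \cite{AV}.
\end{itemize}
In each case we take the disjoint union over all numerical invariants.
The connected components of $\overline{\bM}$ and of $\bF$ are complete
because singular surfaces have been admitted.

Are the singular surfaces always needed? A rigid surface does not need
them. On the other hand, every curve of genus at least $2$ can be
degenerated, and one might expect the same of every surface of general
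type which is not rigid. So we ask whether a connected component of
positive dimension can be complete and consist of smooth surfaces only,
and if so, what it can look like.

We show that such components exist, and we determine the smooth ones of
dimension one.

\begin{thm}\label{main}
For a curve $Z$ the following are equivalent.
\begin{enumerate}
\item $Z$ can be defined over a number field.
\item $Z$ is isomorphic to a connected component of $\bM$.
\item There is a Kodaira fibration whose connected components in $\bM$,
in $\overline{\bM}$ and in $\bF$ are all isomorphic to $Z$ as schemes,
and consist entirely of Kodaira fibrations.
\end{enumerate}
\end{thm}

In particular $\bP^1$ occurs, and so does every elliptic curve with
algebraic $j$-invariant. If one multiple fiber is allowed, one gains a
dimension.

\begin{thm}\label{second}
The space $\bM$ has a projective connected component of dimension $2$,
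all of whose points are smooth surfaces with ample canonical bundle.
It is also a connected component of $\overline{\bM}$.
\end{thm}

\subsection{Our approach}
Complete families of Kodaira fibrations are easy to find: pull back a
fixed one along covers of the base whose branch points move without
meeting. Such a family does not fill a component. The ramification
points can also be moved independently of each other, and the
difficulty is to forbid these extra deformations.

We start from a surface $X$ with two smooth fibrations $p$ and $q$,
built from a triangle group, such that $p$ is rigid in a sense which
survives every finite base change. A fiber $B$ of $q$ is a multisection
of $p$. Pull $p$ back to $B$, and take a cover branched along the
tautological section. The new surface remembers the section, so its
deformations are exactly those of the curve $B$ inside $X$. The only
way to move $B$ inside $X$ is as a fiber of $q$, and no fiber of $q$ is
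singular. By Belyi's theorem we can arrange that the base of $q$, modulo
the symmetries of the construction, is the given curve $Z$.

\subsection{Comparison with earlier work}
The covering construction is due to Kodaira \cite{Kod} and Parshin
\cite{Par}, and Lemma \ref{vanishing} is Arakelov's rigidity theorem
\cite{Ara}. Deformations of Kodaira's surfaces were studied by Kas
\cite{Kas} and by Jost and Yau \cite{JY}; see \cite{Cat} for a survey.
Catanese and Rollenske \cite{CR} obtained rigid Kodaira fibrations from
disjoint graphs of automorphisms of a triangle curve. Section
\ref{sec:rigid} is a variant of their idea. Rollenske \cite{Rol}
described the stable degenerations of a class of Kodaira fibrations.
We know of no earlier example of a complete component of $\bM$ of
positive dimension.

Vakil \cite{Vak} showed that moduli spaces of surfaces have arbitrary
singularities; his statement is local. Diaz, Donagi and Harbater
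\cite{DDH} and Ellenberg and McReynolds \cite{EM} used Belyi's theorem
to realize every curve over a number field, birationally, as a Hurwitz
space and as a Teichm\"uller curve. Theorem \ref{main} is in the same
spirit, but those spaces always have cusps. For explicit complete curves
in $\cM_\gamma$, which of course are not components, see
\cite{GR,Ste}.

\subsection{What is not proved}
These theorems fall short of a description of all complete components.
We do not know whether $\bM$ has complete components of dimension
greater than $2$, and we do not identify the surface in Theorem
\ref{second}. Nothing here improves the known bounds on the dimension of
complete subvarieties of $\cM_\gamma$.

\section{The vanishing lemma}

\begin{dfn}
A \emph{smooth fibered surface} $(f,D)$ consists of a smooth projective
morphism $f\colon S\to B$, whose base and fibers are curves of genus at
least $2$, and a divisor $D\subset S$ which is \'etale over $B$. We set
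\[
V(f,D)=R^1f_*\bigl(T_{S/B}(-D)\bigr).
\]
This is a vector bundle whose formation commutes with base change. The
sequence
\begin{equation}\label{tangent}
0\to T_{S/B}(-D)\to T_S(-\log D)\to f^*T_B\to0
\end{equation}
defines the Kodaira--Spencer map $\rho\colon T_B\to V(f,D)$. We set
\[
K(f,D)=\ker\bigl(H^1(\rho)\colon H^1(B,T_B)\to H^1(B,V(f,D))\bigr).
\]
When $D$ is empty we drop it from the notation. In that case $f$ is a
Kodaira fibration exactly when $\rho\ne0$.
\end{dfn}

We will often use that pullback along a finite morphism of curves is
injective on the cohomology of a vector bundle. This follows from the
existence of the trace.

\begin{vlem}\label{vanishing}
Let $f\colon S\to B$ be a Kodaira fibration and $\phi\colon B'\to B$ a
finite morphism of curves. Then $H^0(B',\phi^*V(f))=0$.
\end{vlem}

\begin{proof}
The pullback is again a Kodaira fibration, so we may assume $B'=B$.
Since $f_*T_{S/B}=0$, the group is $H^1(S,\omega_{S/B}^{-1})$. By
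\cite{Ara} the line bundle $\omega_{S/B}$ is nef and
$\omega_{S/B}^2>0$. The Kawamata--Viehweg theorem gives the vanishing.
\end{proof}

The same positivity shows that $K_S$ is nef and big. As $S$ contains no
rational curve, $K_S$ is ample.

\begin{cor}\label{deformations}
Let $f\colon S\to B$ be a Kodaira fibration. The differential of $f$
induces an isomorphism
\[
H^1(S,T_S)\simeq K(f).
\]
The space of first order deformations of the fibered surface $f$, with
$B$ allowed to vary, is also $K(f)$. In both cases a deformation of $f$
is sent to the Kodaira--Spencer class of the induced deformation of $B$.
\end{cor}

\begin{proof}
The bundle $f_*\omega_{S/B}$ is nef and $T_B$ has negative degree, so
$T_B\otimes R^1f_*\cO_S$ has no nonzero sections. Hence
$H^1(S,f^*T_B)=H^1(B,T_B)$. Also $H^{i+1}(S,T_{S/B})=H^i(B,V(f))$. The
cohomology sequence of \eqref{tangent} therefore reads
\[
H^0(B,V(f))\to H^1(S,T_S)\to H^1(B,T_B)\to H^1(B,V(f)).
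\]
The last arrow is $\pm H^1(\rho)$, and the first term is zero by Lemma
\ref{vanishing}.

First order deformations of the morphism $B\to\cM_\gamma$ with varying
source are classified by the first hypercohomology group of the complex
$T_B\to V(f)$. This group is an extension of $K(f)$ by $H^0(B,V(f))=0$.
\end{proof}

\section{Covers of fibered surfaces}

\begin{lem}\label{galois}
Let $(f\colon S\to B,D)$ and $f'\colon S'\to B$ be smooth fibered
surfaces. Let $\pi\colon S'\to S$ be a Galois cover over $B$, branched
exactly along $D$. Then $V(f,D)$ is a direct summand of $V(f')$, and the
Kodaira--Spencer map of $f'$ is that of $(f,D)$ followed by the
inclusion. In particular $K(f')=K(f,D)$.
\end{lem}

\begin{proof}
Let $G$ be the Galois group. Near a point over $D$ the cover has the
form $(b,w)\mapsto(b,w^e)$ with $e\ge2$, where $b$ is a coordinate on
$B$. Therefore
\[
(\pi_*T_{S'/B})^G=T_{S/B}(-D),\qquad (\pi_*T_{S'})^G=T_S(-\log D).
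\]
So the sequence \eqref{tangent} for $(f,D)$ is the invariant part of
the direct image of the same sequence for $f'$.
\end{proof}

We need covers which depend on no choices, so that every symmetry lifts
to them.

\begin{dfn}
Let $(f\colon S\to B,D)$ be a smooth fibered surface. Suppose that each
component $D_i$ of $D$ is given a \emph{weight} $e_i\ge2$. Let $\Omega$
be the quotient of $\pi_1(S\smallsetminus D)$ by the normal subgroup
generated by the $e_i$-th powers of the meridians of the $D_i$. The
intersection of all subgroups of $\Omega$ of index at most $N$ is a
characteristic subgroup of finite index. We denote by
\[
S^{[N]}\to S
\]
the corresponding normal branched cover.
\end{dfn}

This cover is Galois, and any isomorphism of weighted pairs $(S,D)$
lifts to it. By the local form used in Lemma \ref{galois}, the surface
$S^{[N]}$ is smooth and $S^{[N]}\to B$ is a submersion. Thus in the
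Stein factorization $S^{[N]}\to B'\to B$ the first map is a smooth
fibered surface and the second is \'etale. The cover
$S^{[N]}\to S\times_BB'$ is Galois.

\begin{lem}\label{covers}
For all large $N$, the cover $S^{[N]}\to S$ has ramification index
exactly $e_i$ over $D_i$, and the Galois group of
$S^{[N]}\to S\times_BB'$ is not abelian.
\end{lem}

\begin{proof}
There is an exact sequence $1\to\Omega_F\to\Omega\to\pi_1(B)\to1$, where
$\Omega_F$ is the orbifold fundamental group of a fiber. This is a
cocompact Fuchsian group of genus at least $2$. So it has a torsion free
characteristic subgroup $\Omega_0$ such that $G=\Omega_F/\Omega_0$ is
finite and not abelian. It suffices to find a subgroup of finite index
in $\Omega$ whose intersection with $\Omega_F$ is $\Omega_0$.

The centralizer of $G$ in $\Omega/\Omega_0$ has finite index. It is a
central extension of $\pi_1(B_1)$ by the center $A$ of $G$, for some
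finite \'etale cover $B_1\to B$. The class of the extension in
$H^2(B_1,A)$ vanishes on an \'etale cover of degree $|A|$. A splitting
over this cover is a subgroup of finite index in $\Omega/\Omega_0$ which
meets $G$ trivially. Take its inverse image in $\Omega$.
\end{proof}

\section{A rigid surface with two fibrations}\label{sec:rigid}

\subsection{Uniformization}
From now on $Z$ is a curve defined over a number field. By Belyi's
theorem \cite{Bel} there is a finite map $Z\to\bP^1$ branched over at
most three points. Let $n\ge6$ be a multiple of all its ramification
indices. Let $\Delta\subset\PSL$ be the triangle group of type
$(n,n,n)$, acting on the upper half plane $\bH$. Then
\[
Z\simeq\Pi\backslash\bH
\]
for a subgroup $\Pi\subset\Delta$ of finite index.

The abelianization of $\Delta$ is $(\bZ/n)^2$, and the three standard
generators have classes $(1,0)$, $(0,1)$ and $(-1,-1)$. So an element
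$\ne1$ of $\Delta$ with a fixed point has a nonzero class of the form
$(k,0)$, $(0,k)$ or $(k,k)$. In particular the commutator subgroup
$\Delta'$ acts freely. The quotient $\Delta'\backslash\bH$ is the Fermat
curve of degree $n$, whose canonical bundle has degree $n(n-3)$.

The normalizer $\widehat\Delta$ of $\Delta$ in $\PSL$ is a Fuchsian
group which contains $\Delta$ with finite index.

\begin{lem}\label{normalizer}
There is a subgroup $\Lambda\subset\Delta'\cap\Pi$ of finite index whose
normalizer in $\widehat\Delta$ is $\Pi$.
\end{lem}

\begin{proof}
Choose $\Lambda_0\subset\Delta'\cap\Pi$ normal of finite index in
$\widehat\Delta$. It is the fundamental group of a curve of genus
$g_0\ge2$. The finite group $\widehat\Delta/\Lambda_0$ acts faithfully
on this curve, hence on $H^1(\Lambda_0,\bZ)$. So for a large prime
$\ell$ there is a class $\chi\in H^1(\Lambda_0,\bZ/\ell)$ whose
stabilizer in $\widehat\Delta$ is $\Lambda_0$.

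Let $\Lambda_1$ be the kernel of $\Lambda_0\to H_1(\Lambda_0,\bZ/\ell)$.
Choose a prime $r\equiv1\pmod\ell$ and an embedding of $\bZ/\ell$ in
$(\bZ/r)^\times$. Under the action of $\Lambda_0/\Lambda_1$ we have an
eigenspace decomposition
\[
H^1(\Lambda_1,\bZ/r)=\bigoplus_{\psi\in H^1(\Lambda_0,\bZ/\ell)}H_\psi .
\]
Each $H_\psi$ is the first cohomology of a local system of rank one on a
curve of genus $g_0$. Its dimension is therefore at least $2g_0-2>0$.
The group $\widehat\Delta$ permutes the $H_\psi$ as it permutes the
$\psi$.

Let $U$ be the sum of the $H_\psi$ with $\psi$ in the orbit $\Pi\chi$.
Let $\Lambda\subset\Lambda_1$ be the common kernel of the elements of
$U$. An element of $\widehat\Delta$ normalizes $\Lambda$ if and only if
it preserves $U$, hence if and only if it preserves $\Pi\chi$. By the
choice of $\chi$, this means that it lies in $\Pi$.
\end{proof}

\subsection{The branch curve}\label{branch}
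Fix such a $\Lambda$, and set $C=\Lambda\backslash\bH$. Let
$\cG'\subset\Delta$ be the set of all elements of class $(1,2)$ or
$(2,5)$, and let
\[
\cG=\Lambda\cup\cG'.
\]
These sets have the following properties.
\begin{enumerate}
\item $\Lambda$ and $\cG'$ are stable under left and right
multiplication by $\Lambda$, and under conjugation by $\Pi$.
\item $\cG'$ generates $\Delta$. Indeed it is a union of cosets of
$\Delta'$, and the classes $(1,2)$ and $(2,5)$ generate $(\bZ/n)^2$.
\item If $\lambda\ne\mu$ lie in $\cG$, then $\lambda^{-1}\mu$ has no
fixed point. Indeed its class is $0$, $\pm(1,2)$, $\pm(2,5)$ or
$\pm(1,3)$, and $n\ge6$.
\item If $d=[\Delta':\Lambda]$, then
\[
|\Lambda\backslash\cG|=1+2d<d\,n(n-3)=2g(C)-2 .
\]
\end{enumerate}

By (3), the graphs $\{(\lambda t,t):t\in\bH\}$, for $\lambda\in\cG$, are
pairwise disjoint. By (1), their union is the inverse image of a divisor
$D\subset C\times C$. This divisor is \'etale over both factors. The
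elements of $\Lambda$ give the diagonal, to which we assign weight $3$.
We assign weight $2$ to all other components.

Fix $N$ large as in Lemma \ref{covers}, and set
\[
X=(C\times C)^{[N]} .
\]
The Stein factorizations of the two projections are smooth fibered
surfaces
\[
p\colon X\to C_1,\qquad q\colon X\to C_2,
\]
where $C_1$ and $C_2$ are \'etale over $C$.

\begin{prp}\label{rigid}
For every finite morphism of curves $\phi\colon B\to C_1$, the map
\[
H^1(B,\phi^*T_{C_1})\to H^1(B,\phi^*V(p))
\]
induced by the Kodaira--Spencer map of $p$ is injective. In particular
$p$ is a Kodaira fibration.
\end{prp}

\begin{proof}
By Lemma \ref{galois} we may replace $V(p)$ by the pullback of
$V(\pr_1,D)$. We may also replace $B$ by a finite cover. Choose
$\Lambda'\subset\Lambda$ normal of finite index in $\Delta$, and set
$C'=\Lambda'\backslash\bH$. We can then assume that $B\to C$ factors
through a map $\phi'\colon B\to C'$. The line bundle $\phi^*T_{C_1}$ is
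identified with $\phi'^*T_{C'}$.

The pullback of $D$ to $C'\times C$ is the disjoint union of the graphs
of the \'etale maps
\[
\sigma_\lambda\colon C'\to C,\qquad u\mapsto\lambda^{-1}u,
\]
for $\lambda\in\cG/\Lambda$. Let $V$ be the pullback of $V(\pr_1,D)$ to
$C'$. Restricting $\pr_2^*T_C$ to these graphs gives an exact sequence
\[
0\to\bigoplus_\lambda\sigma_\lambda^*T_C\to V\to
H^1(C,T_C)\otimes\cO_{C'}\to0 .
\]
The underlying family of curves is constant and only the marked points
move. So the Kodaira--Spencer map takes values in the first term, and
its components are $d\sigma_\lambda$, up to a common sign. After
pullback to $B$, the connecting map sends $\xi\in H^1(C,T_C)$ to the
collection of its pullbacks along the maps $\sigma_\lambda\phi'$, again
up to a common sign.

Identify $\sigma_\lambda^*T_C$ with $T_{C'}$ by $d\sigma_\lambda$.
Suppose that $\eta\in H^1(B,\phi'^*T_{C'})$ maps to zero in
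$H^1(B,\phi'^*V)$. Then there is $\xi\in H^1(C,T_C)$ such that
\[
\eta=\phi'^*\sigma_\lambda^*\xi\qquad\text{for all }\lambda\in\cG .
\]
Since $\phi'^*$ is injective, the classes
$\sigma_\lambda^*\xi\in H^1(C',T_{C'})$ are all equal. Thus
$\sigma_1^*\xi$ is fixed by every element of $\cG$, and so by $\Delta$.
But $\Delta\backslash C'=\bP^1$, with three branch points, and hence
\[
H^1(C',T_{C'})^\Delta=H^1(\bP^1,\cO(-1))=0 .
\]
Therefore $\eta=0$. The last assertion follows because
$H^1(C_1,T_{C_1})\ne0$.
\end{proof}

\section{The family of fibered surfaces}\label{sec:family}

Let $\beta\colon B\to X$ be a morphism from a curve such that $p\beta$
is finite. The pullback
\[
p_\beta\colon B\times_{C_1}X\to B
\]
has a tautological section, the graph of $\beta$. We call its image
$\delta_\beta$. The next statement says that deforming this pointed
family is the same, to first order, as deforming $\beta$.

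\begin{prp}\label{section}
We have
\[
K(p_\beta,\delta_\beta)=\ker\bigl(H^1(B,T_B)\to H^1(B,\beta^*T_X)\bigr).
\]
\end{prp}

\begin{proof}
Let $h$ be the genus of the fibers of $p$, and write $\phi=p\beta$. The
surface $X$ is the fiber product $C_1\times_{\cM_h}\cM_{h,1}$. The
pointed family $(p_\beta,\delta_\beta)$ is classified by the composite
$B\to X\to\cM_{h,1}$. Pulling back the tangent sequences of $X\to C_1$
and of $\cM_{h,1}\to\cM_h$, we get a commutative diagram with exact rows
\[
\begin{array}{ccccccccc}
0&\to&\beta^*T_{X/C_1}&\to&\beta^*T_X&\to&\phi^*T_{C_1}&\to&0\\
&&\|&&\downarrow&&\downarrow&&\\
0&\to&\beta^*T_{X/C_1}&\to&V(p_\beta,\delta_\beta)&\to&\phi^*V(p)&\to&0.
\end{array}
\]
The Kodaira--Spencer map of $(p_\beta,\delta_\beta)$ is $d\beta$
followed by the middle arrow. So it suffices to show that the middle
arrow is injective on $H^1$.

By Proposition \ref{rigid}, a class in its kernel maps to zero in
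$H^1(B,\phi^*T_{C_1})$. It therefore comes from
$H^1(B,\beta^*T_{X/C_1})$. This group injects into
$H^1(B,V(p_\beta,\delta_\beta))$, because $H^0(B,\phi^*V(p))=0$ by Lemma
\ref{vanishing}.
\end{proof}

\subsection{Construction}\label{construction}
Fix a lifting $\bH\to C_2$ of $\bH\to C$. For $t\in\bH$ let
$Q_t\subset X$ be the fiber of $q$ over the image of $t$. Let
\[
Y_t=Q_t\times_{C_1}X\to Q_t,
\]
with its tautological section, to which we assign weight $2$. These
pairs form a holomorphic family over $\bH$, which is topologically
trivial. So a single integer $N'$ satisfies Lemma \ref{covers} for all
$t$, and the surfaces $Y_t^{[N']}$ form a holomorphic family.

Let $Y_t^{[N']}\to Q_t'$ be the Stein factorization, and let $\gamma$ be
the genus of its fibers. Fix an integer $m>\gamma$. Let $B_t\to Q_t'$ be
the maximal abelian \'etale cover of exponent $m$; its genus is greater
than $\gamma$. We define
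\[
f_t\colon S_t=Y_t^{[N']}\times_{Q_t'}B_t\longrightarrow B_t .
\]
This is a holomorphic family of smooth fibered surfaces over $\bH$.

Let $\beta_t\colon B_t\to X$ be the natural map, which is \'etale onto
$Q_t$. Then $S_t$ is a Galois cover of $B_t\times_{C_1}X$, branched
exactly along $\delta_{\beta_t}$. By Lemma \ref{galois} and Proposition
\ref{rigid}, each $f_t$ is a Kodaira fibration.

Let $\psi_t\colon B_t\to C$ be the composite of $\beta_t$ with the first
projection, and let $R_t$ be its ramification divisor. Its branch points
are the images of the points of $\cG t$. Every point over the image of
$\Lambda t$ has ramification index $3$, and every point over the image
of $\cG't$ has index $2$. We identify $\psi_t^*T_C$ with $T_{B_t}(R_t)$.

\begin{prp}\label{line}
Let $\xi_t\in H^1(B_t,T_{B_t})$ be the Kodaira--Spencer class of the
family of curves $B_t$ in the direction $\partial/\partial t$.
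\begin{enumerate}
\item $\xi_t$ is the coboundary of a section $\nu_t$ of
$T_{B_t}(R_t)/T_{B_t}$ whose polar divisor is exactly $R_t$.
\item $\xi_t\ne0$, and $K(f_t)$ is the line spanned by $\xi_t$.
\end{enumerate}
\end{prp}

\begin{proof}
The maps $\psi_t$ have a fixed target. So, up to sign, $\xi_t$ is the
coboundary of the class of $\partial\psi_t/\partial t$ in
$\psi_t^*T_C/T_{B_t}$. Near a ramification point the family of maps has
the form
\[
\psi_t(w)=\lambda(t)+w^e,\qquad\lambda\in\cG .
\]
Since $\lambda'(t)\ne0$, this class generates $\psi_t^*T_C/T_{B_t}$ at
each point of $R_t$. This proves (1). The coboundary map is injective
because $\psi_t^*T_C$ has negative degree. Hence $\xi_t\ne0$.

By Lemma \ref{galois} and Proposition \ref{section}, $K(f_t)$ is the
kernel of
\[
H^1(B_t,T_{B_t})\to H^1(B_t,\beta_t^*T_X).
\]
As $\beta_t$ is \'etale onto a fiber of $q$, there is an exact sequence
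\[
0\to T_{B_t}\to\beta_t^*T_X\to\cO_{B_t}\to0 .
\]
So this kernel has dimension at most $1$. It contains $\xi_t$ by
Corollary \ref{deformations}.
\end{proof}

\begin{cor}\label{universal}
At each point of $\bH$, the family is the universal deformation both of
the surface $S_t$ and of the fibered surface $f_t$.
\end{cor}

\begin{proof}
The base is smooth. By Corollary \ref{deformations} and Proposition
\ref{line}, the Kodaira--Spencer map is an isomorphism onto the tangent
space of either deformation problem. Neither object has infinitesimal
automorphisms.
\end{proof}

\section{Isomorphisms between members of the family}

\begin{lem}\label{invariance}
If $g\in\Pi$, the fibered surfaces $f_t$ and $f_{gt}$ are isomorphic.
\end{lem}

\begin{proof}
By \ref{branch}(1), the pair $(g,g)$ induces an automorphism of
$C\times C$ which preserves $D$ and its weights. It lifts to an
automorphism of $X$. Any lifting respects both fibrations, and carries
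$Q_t$ to a connected component of the inverse image of $C\times\{gt\}$.
The deck group permutes these components transitively, so some lifting
carries $Q_t$ to $Q_{gt}$. It induces an isomorphism $Y_t\to Y_{gt}$
which respects the fibrations and the sections. The remaining steps of
\ref{construction} are compatible with isomorphisms.
\end{proof}

For the converse we need two simple facts.

\begin{lem}\label{unique}
Let $f\colon S\to B$ be a Kodaira fibration with fibers of genus
$\gamma<g(B)$. Then $f$ is the only fibration of $S$ with connected
fibers of genus $\gamma$.
\end{lem}

\begin{proof}
Let $F$ be a fiber of $f$, and $F'$ a fiber of another such fibration.
Then $(F+F')^2\ge2$, and the Hodge index theorem gives
\[
2K_S^2\le\bigl(K_S\cdot(F+F')\bigr)^2=16(\gamma-1)^2 .
\]
On the other hand
$K_S^2=\omega_{S/B}^2+8(\gamma-1)(g(B)-1)>8(\gamma-1)^2$.
\end{proof}

\begin{lem}\label{metric}
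Let $\psi,\psi'\colon B\to C$ be finite morphisms of curves with the same
ramification divisor. Let
$\tilde\psi,\tilde\psi'\colon\widetilde B\to\bH$ be liftings to the
universal covers. Then $\tilde\psi'=g\tilde\psi$ for some $g$ in the
commensurator of $\Lambda$ in $\PSL$.
\end{lem}

\begin{proof}
Let $\mu$ be the hyperbolic area form of $C$. By hypothesis
$\psi'^*\mu=e^{2u}\psi^*\mu$ for a smooth real function $u$ on $B$. Both
metrics have curvature $-1$, so
\[
2i\,\partial\bar\partial u=(e^{2u}-1)\,\psi^*\mu .
\]
This holds away from the ramification points, and hence everywhere.
Multiply by $u$ and integrate. The left side becomes nonpositive, while
$u(e^{2u}-1)\ge0$ with equality only where $u=0$. So $u=0$.

Near an unramified point, $\tilde\psi'\circ\tilde\psi^{-1}$ is now an
orientation preserving local isometry of $\bH$. It is thus the
restriction of some $g\in\PSL$, and $\tilde\psi'=g\tilde\psi$ by analytic
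continuation. The element $g$ conjugates $\psi_*\pi_1(B)$ to
$\psi'_*\pi_1(B)$, and both groups have finite index in $\Lambda$.
\end{proof}

The commensurator of $\Lambda$ contains $\Delta$. It is countable, since
each of its elements is determined by the isomorphism which it induces
between two subgroups of finite index in $\Lambda$. Call $t\in\bH$
\emph{general} if its stabilizer in the commensurator is trivial. All
but countably many points are general.

\begin{prp}\label{torelli}
Suppose that $t$ is general and that the surfaces $S_t$ and $S_{t'}$ are
isomorphic. Then $t'\in\Pi t$.
\end{prp}

\begin{proof}
{\sc Step 1: recovering the base.}
By Lemma \ref{unique}, an isomorphism $S_t\to S_{t'}$ lies over an
isomorphism $\alpha\colon B_t\to B_{t'}$. Then $\alpha^*$ carries
$K(f_{t'})$ to $K(f_t)$. By Proposition \ref{line} we have
$\alpha^*\xi_{t'}=c\,\xi_t$ for some $c\ne0$.

{\sc Step 2: recovering the ramification divisor.}
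Write $B=B_t$, $R=R_t$ and $R'=\alpha^*R_{t'}$. By \ref{branch}(4) and
the Hurwitz formula,
\[
\deg R<(\deg\psi_t)(2g(C)-2)=2g(B)-2-\deg R .
\]
Since $\deg R'=\deg R$, the line bundle $T_B(R+R')$ has negative degree.
So the coboundary map
\[
H^0\bigl(B,T_B(R+R')/T_B\bigr)\to H^1(B,T_B)
\]
is injective. Step 1 now gives $\alpha^*\nu_{t'}=c\,\nu_t$. Comparing
polar divisors, we get $R'=R$.

{\sc Step 3: recovering the parameter.}
Apply Lemma \ref{metric} to $\psi=\psi_t$ and $\psi'=\psi_{t'}\alpha$,
and let $g$ be the resulting element of the commensurator. The map
$\tilde\psi\colon\widetilde B\to\bH$ is surjective. The images of its
points of local degree $3$ form the set $\Lambda t$, and the images of
its points of local degree $2$ form the set $\cG't$. The same holds for
$\tilde\psi'$ and $t'$. Hence
\[
g\Lambda t=\Lambda t',\qquad g\,\cG't=\cG't' .
\]
After multiplying $g$ on the left by an element of $\Lambda$, we may
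assume that $gt=t'$. Since $t$ is general, the two equalities become
\[
g\Lambda=\Lambda g,\qquad g\,\cG'=\cG'g .
\]
By \ref{branch}(2), the second shows that $g\in\widehat\Delta$. By Lemma
\ref{normalizer}, the first then shows that $g\in\Pi$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Clearly (3) implies (2). The scheme $\bM$ is defined over $\mathbf Q$,
and its connected components are of finite type. So each of them is
defined over a number field, and (2) implies (1).

Assume (1), and construct the family $f_t\colon S_t\to B_t$ as above. Let
$M$ be any one of $\bM$, $\overline{\bM}$ and $\bF$. Near the point
corresponding to $f_t$, the analytic space $M$ is the quotient of the
base of the universal deformation by a finite group. By Corollary
\ref{universal}, the classifying map $\bH\to M$ is therefore open, and
$M$ is smooth of dimension $1$ along its image.

By Lemma \ref{invariance} this map factors through
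$Z=\Pi\backslash\bH$. Its image is thus compact, connected and open. So
the image is a connected component $M_0$ of $M$. It is a curve, and all
its points are Kodaira fibrations.

By Proposition \ref{torelli}, the surjective morphism $Z\to M_0$ has
infinitely many fibers consisting of a single point. It therefore has
degree $1$, and is an isomorphism.\qed

\section{Twisting along a fiber}

Abramovich and Vistoli give the base of a fibered surface an orbifold
structure at its nodes. We now put an orbifold point at a smooth point
of the base instead. Its position will be a second modulus. As there is
only one such point, it has nothing to collide with.

\subsection{The twisted surfaces}
Take the family of Section \ref{sec:family}, for any $Z$. Apply Lemma
\ref{covers} to $f_t$, with empty divisor and a large integer $N''$. We
obtain a holomorphic family of Kodaira fibrations
\[
f'_t\colon S'_t=S_t^{[N'']}\to B'_t ,
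\]
and a nonabelian finite group $G$ which acts freely on $S'_t$ over
$B'_t$. The curve $B'_t$ is \'etale over $B_t$. By Lemma \ref{galois},
the proof of Proposition \ref{line} applies to $f'_t$. It shows that
$K(f'_t)$ is a line, spanned by the Kodaira--Spencer class of the family
$B'_t$.

Let $y\in B'_t$, and let $\theta\colon\pi_1(B'_t\smallsetminus y)\to G$
be a homomorphism which is nontrivial on a small loop around $y$. Such
homomorphisms exist: send the first two standard generators to
noncommuting elements, and the others to $1$. Let $H$ be the image of
$\theta$, and let $\pi\colon P\to B'_t$ be the corresponding connected
$H$-cover. It is branched exactly over $y$. We set
\[
\Sigma(t,y,\theta)=(P\times_{B'_t}S'_t)/H ,
\]
where $H$ acts diagonally. The action is free, and $P\times_{B'_t}S'_t$
is a Kodaira fibration over $P$. So $\Sigma(t,y,\theta)$ is a smooth
projective surface with ample canonical bundle. It is fibered over
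$B'_t$, with a multiple fiber at $y$.

The triples $(t,y,\theta)$, with $\theta$ taken up to conjugation, form
a finite unramified cover $W$ of the total space of the family $B'_t$.
Thus $W$ is a nonempty complex manifold of dimension $2$, proper over
$\bH$. Locally on $W$, the surfaces $\Sigma(t,y,\theta)$ form a
holomorphic family.

\begin{prp}\label{twisted}
At each point of $W$, this family is a universal deformation.
\end{prp}

\begin{proof}
We drop $t$ from the notation. Let $f'_P$ be the pullback of $f'$ to
$P$. The isomorphism of Corollary \ref{deformations} is natural, so
\[
H^1(\Sigma,T_\Sigma)=K(f'_P)^H\subset H^1(P,T_P)^H=H^1(B',T_{B'}(-y)).
\]
On the last space, the map whose kernel defines $K(f'_P)$ is the
composite
\[
H^1(B',T_{B'}(-y))\to H^1(B',T_{B'})\to H^1(B',V(f'))
\to H^1(P,\pi^*V(f')).
\]
The third arrow is injective. The second has kernel $K(f')$. The first
is surjective, and its kernel is the tangent line to $B'$ at $y$. So
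$H^1(\Sigma,T_\Sigma)$ has dimension $2$.

Under the inclusion above, the Kodaira--Spencer map of our family is that
of the family of pointed curves $(B'_t,y)$. Moving $y$ gives the kernel
of the first arrow. Moving $t$ gives a class which maps to a generator
of $K(f')$. Hence the Kodaira--Spencer map is an isomorphism.
\end{proof}

\subsection{Proof of Theorem \ref{second}}
By Proposition \ref{twisted}, the classifying map $W\to\bM$ is open, and
$\bM$ has dimension $2$ at each point of its image.

The group $\Pi$ is cocompact, so there is a compact set $A\subset\bH$
with $\Pi A=\bH$. The isomorphisms of Lemma \ref{invariance} lift to the
surfaces $S'_t$. The liftings respect the fibrations, and respect the
action of $G$ up to an automorphism of $G$. So every
$\Sigma(t,y,\theta)$ is isomorphic to one with $t\in A$. As $W$ is proper
over $\bH$, its image in $\bM$ is compact.

The image is therefore a union of connected components, both of $\bM$
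and of $\overline{\bM}$. Each of these components is compact, and is
quasi-projective by \cite{Gie}. It is thus projective.\qed

\end{document}
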